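\documentclass{amsart}

\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\L{{\mathbb L}}
\def\V{{\mathbb V}}
\def\Gm{{\mathbb G_m}}
\def\Zhat{{\widehat\Z}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\U{{\mathcal U}}
\def\X{{\mathcal X}}
\def\f{{\mathfrak f}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\fP{{\mathfrak P}}
\def\e{{\epsilon}}
\def\Shat{{\widehat S}}
\def\Xhat{{\widehat X}}
\def\Xbar{{\overline X}}
\def\Ghat{{\widehat\cG}}
\def\Gbar{{\overline\cG}}
\def\Uhat{{\widehat\U}}
\def\Ubar{{\overline\U}}
\def\vv{{\vec{\mathsf v}}}
\def\ww{{\vec{\mathsf w}}}
\def\qq{{\vec{\mathsf q}}}
\def\dd{{\mathbf d}}
\def\MHS{{\mathsf{MHS}}}
\def\MTM{{\mathsf{MTM}}}
\def\MT{{\mathrm{MT}}}
\def\un{{\mathrm{un}}}
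\def\gold{\{\ ,\ \}}
\def\ctens{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Goldman--Turaev Lie Bialgebra is Motivic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 17B62, 14F35; Secondary 14C30, 14H30, 57K20}

\keywords{Turaev cobracket, Goldman bracket, motive, Galois action, surface braid group}

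\begin{abstract}
We prove that the $I$-adically completed Goldman bracket and Turaev cobracket of a smooth curve over a subfield of $\C$ are morphisms of Nori motives, and that their profinite completions are Galois equivariant. No condition is imposed on the framing, which enters as a variable. The cobracket of a fixed framing is a morphism of mixed Hodge structure if and only if the framing is homotopic to an algebraic one. The proofs express both operations through commutators of braids on two strings. We also prove the mixed Tate hypothesis in Hain's work on the Kashiwara--Vergne problem, and show that the surjection he derives from it is an isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

For a connected space $Y$, let $\lambda(Y)$ be the set of conjugacy classes $|\gamma|$ in its fundamental group. Let $S$ be a connected oriented surface. The {\em Goldman bracket} \cite{goldman} on $\Z\lambda(S)$ is given on transverse loops by
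$$
\{\alpha,\beta\} = \sum_{p\in\alpha\cap\beta}\e_p\,|\alpha_p\beta_p|,
$$
where $\e_p$ is the local intersection number and $\alpha_p,\beta_p$ are the loops rebased at $p$.

Let $\Shat$ be the space of non-zero tangent vectors of $S$, and let $\tau$ be the positive loop in a fiber of $\Shat\to S$. Taking velocities identifies regular homotopy classes of immersed loops $\gamma$ with elements $\dot\gamma$ of $\lambda(\Shat)$. A transverse double point $p$ cuts $\gamma$ into loops $\gamma_p'$ and $\gamma_p''$, whose initial velocities have intersection number $\e_p$. Turaev's formula \cite{turaev}
$$
\vec\delta(\dot\gamma) = \sum_p \e_p\,|\gamma_p'|\wedge|\gamma_p''|,\qquad a\wedge b := a\otimes b-b\otimes a,
$$
defines a map $\vec\delta:\Z\lambda(\Shat)\to\Z\lambda(S)^{\otimes 2}$. For $f\in H^1(\Shat)$, with any coefficients, set
\begin{equation}
\label{eqn:delta}
\delta_f(\gamma) = f(\tau)\,\vec\delta(\vec\gamma) - f(\vec\gamma)\,|\gamma|\wedge|1|.
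\end{equation}
This does not depend on the lift $\vec\gamma$ of $\gamma$ to $\Shat$, and it is linear in $f$. Homotopy classes of framings $\xi$ of $S$ correspond, by the rotation number, to integral classes $f$ with $f(\tau)=1$. For these, $\delta_f$ is the {\em Turaev cobracket} $\delta_\xi$. A class $f\in H^1(\Shat;\Q)$ with $f(\tau)=1$ will be called a {\em rational framing}; cf.\ \cite{kawazumi,taniguchi}. The bracket and cobracket extend to the completion $\Q\lambda(S)^\wedge$ with respect to the augmentation ideal $I$ of $\Q\pi_1(S)$ \cite{kk}.

When $S$ is a complex algebraic curve $X$, this completion carries a pro-mixed Hodge structure (MHS). Hain proved that, after a Tate twist, the bracket is a morphism of MHS \cite{hain:goldman}, and that so is $\delta_\xi$ if $\xi$ is algebraic \cite[Thm.~1]{hain:turaev}. He asked whether the bracket is motivic and whether its profinite completion is Galois equivariant \cite[\S1.2]{hain:goldman}. Our first two theorems answer both questions, for the cobracket as well as the bracket, with no hypothesis on the framing.

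\begin{bigtheorem}
\label{thm:motivic}
Let $X$ be a smooth, geometrically connected curve, affine or projective, over a subfield $k$ of $\C$. Then
\begin{align*}
\gold &: \Q\lambda(X)^\wedge\ctens\Q\lambda(X)^\wedge\to\Q\lambda(X)^\wedge\otimes\Q(1),\\
\vec\delta &: \Q\lambda(\Xhat)^\wedge\to\Q\lambda(X)^\wedge\ctens\Q\lambda(X)^\wedge\otimes\Q(1),\\
\delta &: H^1(\Xhat)\otimes\Q\lambda(X)^\wedge\to\Q\lambda(X)^\wedge\ctens\Q\lambda(X)^\wedge,\quad f\otimes\gamma\mapsto\delta_f(\gamma),
\end{align*}
are morphisms of pro-objects of the category of Nori motives over $k$.
\end{bigtheorem}

Hain's theorems follow on taking Hodge realizations, as an algebraic framing spans a copy of $\Q(-1)$ in $H^1(\Xhat)$. The Hodge realization of Theorem~\ref{thm:motivic} can in turn be derived from his results by shrinking $X$. That does not give the theorem itself, since the Hodge realization functor is not known to be full.

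Let $\Zhat[[\lambda(Y)]]$ be the inverse limit of the free $\Z/m$-modules on the sets of conjugacy classes of the finite quotients of $\pi_1(Y)$. When $Y$ is a variety over $k$, the group $\Gal(\bar k/k)$ acts on it through its outer action on the geometric \'etale fundamental group.

\begin{bigtheorem}
\label{thm:galois}
The three maps in Theorem~\ref{thm:motivic} have continuous profinite analogues, in which $\Q\lambda(\ )^\wedge$, $\Q(1)$ and $H^1(\Xhat)$ are replaced by $\Zhat[[\lambda(\ )]]$, $\Zhat(1)$ and $H^1(\Xhat;\Zhat)$. All three are $\Gal(\bar k/k)$-equivariant.
\end{bigtheorem}

We can now say exactly which individual cobrackets are morphisms. A nowhere vanishing algebraic section $\eta$ of $(TX_\C)^{\otimes m}$, where $m>0$, defines the unit $u_\eta(v)=v^{\otimes m}/\eta$ on $\Xhat_\C$. We call the rational framings
$$
f_\eta := \frac{1}{2\pi i\,m}\,[d\log u_\eta]
$$
{\em quasi-algebraic}.

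\begin{bigtheorem}
\label{thm:converse}
Suppose that $k$ is finitely generated over $\Q$ and that $f$ is a rational framing of $X(\C)$. The following conditions on $f$ and on
$$
\delta_f:\Q\lambda(X)^\wedge\otimes\Q(-1)\to\Q\lambda(X)^\wedge\ctens\Q\lambda(X)^\wedge
$$
are equivalent:
\begin{enumerate}
\item $\delta_f$ is a morphism of MHS;
\item for some prime $\ell$, the $\ell$-adic form of $\delta_f$ commutes with an open subgroup of $\Gal(\bar k/k)$;
\item $\delta_f$ is a morphism of motives over a finite extension of $k$;
\item $f$ is quasi-algebraic.
\end{enumerate}
When $f$ is the class of a framing $\xi$, they hold if and only if $\xi$ is homotopic to a nowhere vanishing algebraic vector field on $X_\C$.
\end{bigtheorem}

Every complex curve is defined over such a $k$, so this includes the converse of \cite[Thm.~1]{hain:turaev}. Remark~\ref{rem:quasi} compares it with the treatment of quasi-algebraic framings in that paper.

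For the remaining results, $X=\Xbar-\{x_0,\dots,x_n\}$ is a complex curve of genus $g$ with $2g-1+n>0$, and $\vv$ is a non-zero tangent vector at $x_0$. Write $\Gbar$ for the Zariski closure in $\Aut\Q\pi_1(X,\vv)^\wedge$ of the mapping class group $\Gamma$ of $(\Xbar,x_1,\dots,x_n,\vv)$, and $\Ubar$ for the kernel of its action on $H_1(\Xbar)$. The {\em local degrees} of a rational framing $f$ are $d_j=1-f(\dot\gamma_j)$, where $\gamma_j$ is a small positive circle about $x_j$. Set $\dd=(d_0,\dots,d_n)$.

A {\em formality isomorphism} for $f$ is an isomorphism of the complete Hopf algebra $\Q\pi_1(X,\vv)^\wedge$ with its completed weight graded with the following properties. It induces the identity on $\Gr^W_\bullet$, it makes the logarithm of the boundary loop homogeneous, and it carries $\gold$ and $\delta_f$ to their associated graded operations. Alekseev, Kawazumi, Kuno and Naef \cite{akkn} related these to the Kashiwara--Vergne problem and determined when they exist. Hain constructed them from the special complex structures that carry a quasi-algebraic framing. By Theorem~\ref{thm:motivic}, any complex structure will do.

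\begin{bigcorollary}
\label{cor:formality}
Let $f$ be a rational framing of $X$. If $g=1$ and $\dd=0$, assume that $f$ is the translation invariant framing. Then each Hodge splitting of the weight filtration of $\Q\pi_1(X,\vv)^\wedge$, composed with a suitable element of $\Ubar(\Q)$, is a formality isomorphism for $f$.
\end{bigcorollary}

Hain's description \cite[Thm.~6]{hain:turaev} of the symmetries of these solutions is conditional on a hypothesis about maximally degenerate stable curves. The normalization of such a curve is a union of copies of $(\P^1;0,1,\infty)$. Call the six images of $\partial/\partial z\in T_0\P^1$ under the automorphisms of $U:=\P^1-\{0,1,\infty\}$ the {\em standard} tangent vectors. Ihara and Nakamura \cite{ihara-nakamura} smooth the $j$th node by an equation $uv=q_j$, where $\partial/\partial u$ and $\partial/\partial v$ are standard. Write $\MTM$ for the category of mixed Tate motives over $\Z$. The next theorem establishes the hypothesis.

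\begin{bigtheorem}
\label{thm:mtm}
Let $X_0$ be a maximally degenerate stable curve of type $(g,n+1)$, let $\vv$ be a standard tangent vector at $x_0$, and let $\qq=\sum_j\pm\partial/\partial q_j$. The limit MHS on $\Q\pi_1(X_\qq,\vv)^\wedge$ and on $\Q\lambda(X_\qq)^\wedge$ are Hodge realizations of pro-objects of $\MTM$.
\end{bigtheorem}

The Mumford--Tate group $\MT_{X,\vv}$ is the image of $\pi_1(\MHS)$ in $\Aut\Q\pi_1(X,\vv)^\wedge$. It normalizes $\Gbar$ by \cite[Lem.~4.5]{hain:torelli}. Set $\Ghat=\Gbar\cdot\MT_{X,\vv}$.

\begin{bigtheorem}
\label{thm:oda}
The surjections of $\pi_1(\MHS)$ onto $\Ghat/\Gbar$ and onto $\pi_1(\MTM)$ have the same kernel. So $\Ghat/\Gbar$ is canonically isomorphic to $\pi_1(\MTM)$.
\end{bigtheorem}

When $f$ is quasi-algebraic, let $\Ubar^\dd$ be the stabilizer of $\delta_f$ in $\Ubar$. Let $\Uhat^\dd$ be the group generated by $\Ubar^\dd$ and the prounipotent radical of $\MT_{X,\vv}$. Hain's solutions of the Kashiwara--Vergne problem are a torsor under $\Uhat^\dd$. Assuming his hypothesis, he showed that the prounipotent radical $\K$ of $\pi_1(\MTM)$ surjects onto $\Uhat^\dd/\Ubar^\dd$.

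\begin{bigcorollary}
\label{cor:krv}
There is a split exact sequence $1\to\Ubar^\dd\to\Uhat^\dd\to\K\to1$.
\end{bigcorollary}

The statements of Theorems~\ref{thm:mtm} and \ref{thm:oda} are due to Hain. A proof of the first, by assembling path torsors of $U$ as in \cite{ihara-nakamura}, was announced in \cite{hain:turaev}, but to our knowledge has not appeared. The second is the Hodge form of Oda's conjecture. Its Lie algebra version is \cite[Thm.~9.3]{hain:johnson}, where it is derived from that conditional argument and the theorems of Brown \cite{brown} and Takao \cite{takao}. Our proof uses Brown's theorem, but not Takao's.

\begin{remark}
We do not claim that $\Uhat^\dd$ is the whole Kashiwara--Vergne group, as conjectured in \cite{hain:turaev}. By Corollary~\ref{cor:krv}, the Lie algebras of $\Uhat^\dd$ and $\Ubar^\dd$ agree in odd weights. Computer calculations in \cite[\S4]{mss} show that, for $n=0$ and large $g$, the kernel of the Enomoto--Satoh trace in degree $7$ is larger than the Johnson image. That kernel lies in the Kashiwara--Vergne Lie algebra \cite{akkn}. Granting those calculations, the two groups differ. We also leave open Hain's question whether the Kawazumi--Kuno action is motivic.
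\end{remark}

The proof of Theorem~\ref{thm:motivic} uses no Hodge theory. It has three steps.
\begin{enumerate}
\item Both operations are written as linking numbers of commutators in the pure braid group of $X$ on two strings (Sections~\ref{sec:braids} and \ref{sec:commutators}).
\item Every automorphism of the unipotent completion of this group that covers a diagonal automorphism of $\pi_1^\un(X)^2$ is shown to preserve the loop about the diagonal, up to conjugation and scaling (Section~\ref{sec:rigidity}).
\item The centralizer of that loop is compared with $\pi_1^\un(\Xhat)$ using the line bundle $\cO(\Delta)$ (Section~\ref{sec:motivic}).
\end{enumerate}
Because of the last two steps, only ordinary base points and morphisms of varieties are needed. Framings are treated in Section~\ref{sec:framings}, and Theorems~\ref{thm:mtm} and \ref{thm:oda} in Sections~\ref{sec:mtm} and \ref{sec:oda}.

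The use of braids to describe loop operations is due to Massuyeau \cite{massuyeau}, and the formulas of the first step are free loop variants of his. Taniguchi \cite{taniguchi} used Massuyeau's formulas to pass from higher genus associators to Kashiwara--Vergne solutions. Naef and Willwacher \cite{nw} describe string topology through configurations of two points. Profinite rigidity statements in the spirit of the second step occur in combinatorial anabelian geometry \cite{hoshi-mochizuki}.

\section{Notation and Conventions}

Paths are composed from left to right, and $[a,b]=aba^{-1}b^{-1}$ in a group. Conjugation by $w$ is $\Ad w$. Topological invariants of a variety over $k\subseteq\C$ are those of its complex points. Tannakian fundamental groups are taken at the Betti fiber functor, and MHS are graded polarizable.

The letter $K$ denotes a field containing $\Q$. Affine $\Q$-groups are reduced, so equivariance of a map and inclusions between closed subgroups can be tested on $K$-points, for varying $K$. We do not record extension of scalars to $K$ in the notation.

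We identify automorphisms of a prounipotent group with those of its Lie algebra. Closed subalgebras of a free pronilpotent Lie algebra are free. Hence two linearly independent elements of such an algebra generate freely, and the centralizer of a non-zero element is its span.

\section{Preliminaries}

\subsection{Motivic fundamental groups}

Let $G$ be the tannakian fundamental group of the category of Nori motives over $k$ with rational coefficients \cite{huber}. Let $\chi$ be its character on $\Q(1)=H_1(\Gm)$. Realization gives homomorphisms $\pi_1(\MHS)\to G$ and $\Gal(\bar k/k)\to G(\Q_\ell)$.

Let $Y$ be a smooth, geometrically connected $k$-variety and $Z$ a non-empty finite set of closed points. The coordinate ring of the unipotent fundamental groupoid of $Y$ on the objects $Z(\C)$ is $H^0$ of the cosimplicial variety $Z\times Y^\bullet\times Z$. It is thereby a Hopf algebroid in ind-motives, functorially in $(Y,Z)$, with the usual Hodge and $\ell$-adic realizations. See \cite{cushman}, \cite[\S3]{deligne-goncharov} and \cite{jacobsen}. An automorphism of a connected groupoid gives an outer automorphism of its vertex group. So we have the following fact, which is all we use about motives.

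\begin{itemize}
\item[(M)] Each $\sigma\in G(K)$ determines an outer automorphism of $\pi_1^\un(Y)_K$. It induces the action of $\sigma$ on $H_1(Y)$ and on $\Q\lambda(Y)^\wedge$. Homomorphisms induced by morphisms of $k$-varieties commute with $\sigma$ up to inner automorphisms of the target.
\end{itemize}
The same holds for $\Gal(\bar k/k)$ and profinite fundamental groups, with $\chi$ the cyclotomic character.

\subsection{A lemma on free algebras}

Let $A=K\langle\langle e_1,\dots,e_r\rangle\rangle$, where $r\ge2$ and the $e_i$ are primitive. Let $I$ be its augmentation ideal. For $m\ge1$, regard $A$ as a subalgebra of $R=A^{\ctens m}$ by the iterated coproduct.

\begin{lemma}
\label{lem:free}
\begin{enumerate}
\item The centralizer of $A$ in $R$ is $K$.
\item If $c_1,\dots,c_r\in R$ satisfy $e_ic_j=c_ie_j$ for all $i,j$, then there is $b\in K$ with $c_i=be_i$ for all $i$.
\end{enumerate}
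\end{lemma}

\begin{proof}
It suffices to treat homogeneous elements. Suppose that $u$ centralizes $A$. Contract $u$ with homogeneous linear forms in all tensor factors but one. The results span a finite dimensional graded subspace of $A$ that is stable under each $\ad e_i$. Its part of top degree is central in $A$, and so has degree $0$. This holds for each factor, which proves (1).

For (2), let the $c_i$ have degree $d$. If $d=0$, the equations with $i\neq j$ force $c_i=0$. Suppose that $d>0$. By the Poincar\'e--Birkhoff--Witt theorem, $R$ is the completed free left $A$-module on $R'=1\otimes A^{\ctens(m-1)}$. So $IR=\bigoplus_l e_lR$ and $R/IR\cong R'$. Right multiplication by $e_j$ on $R/IR$ corresponds to $-\ad e_j$ on $R'$. As $c_ie_j\in IR$ for all $j$, part (1) shows that $c_i\in IR$.

Write $c_i=\sum_l e_lb_{li}$. The equations become $b_{li}e_j=0$ for $l\neq i$, and $b_{ii}e_j=c_j$. Since $R$ has no zero divisors, $b_{li}=0$ for $l\neq i$ and $b=b_{ii}$ is independent of $i$. Then $e_ib=c_i=be_i$, so $b\in K$ by (1).
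\end{proof}

\section{Braids on Two Strings}
\label{sec:braids}

In Sections~\ref{sec:braids}--\ref{sec:rigidity}, $S$ is an oriented surface without boundary whose fundamental group $\pi=\pi_1(S,x)$ is free of finite rank $r\ge2$. Set $C=S^2-\Delta$, where $\Delta$ is the diagonal. Base it at $(x',x)$, where $x'$ is close to $x$, and identify $\pi_1(S,x')$ with $\pi$ by a short arc. Set
$$
P=\pi_1(C),\qquad N=\ker(P\to\pi\times\pi),\qquad \vec\pi=\pi_1(\Shat)\cong\pi\times\Z.
$$
Displacing the first point from the second in the direction of a tangent vector defines a map $\Shat\to C$. It induces a homomorphism $j:\vec\pi\to P$ that covers the diagonal of $\pi\times\pi$. We write $\tau$ for $j(\tau)$ as well.

The kernel $F=\pi_1(S-\{x\},x')$ of the second projection is freely generated by $\tau$ and lifts of a basis of $\pi$. So $F\cong\pi*\langle\tau\rangle$, and $N$ is the normal closure of $\tau$ in $F$. Also $P=F\cdot j(\vec\pi)$, and $j(\vec\pi)$ centralizes $\tau$.

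\subsection{Linking numbers}

Let $\widetilde S$ be the universal cover of $S$. The preimage of $\Delta$ in $\widetilde S^2$ is the disjoint union of the surfaces $\Delta_h=\{(hz,z)\}$, $h\in\pi$. Co-orient $\Delta_h$ by $z_1-hz_2$, computed in an oriented chart. An element $\nu$ of $N$ lifts to a loop in $\widetilde S^2$, which bounds a disk $D$. Define
$$
\lk(\nu)=\sum_{h\in\pi}(D\cdot\Delta_h)\,h\in\Z\pi.
$$
This is a well defined homomorphism, as $\widetilde S^2$ is contractible. The deck transformation $(\alpha,\beta)$ takes $\Delta_h$ to $\Delta_{\alpha h\beta^{-1}}$. Hence
\begin{equation}
\label{eqn:lk}
\lk(\tau)=1,\qquad \lk(p\nu p^{-1})=\alpha\lk(\nu)\beta^{-1}\quad\text{when $p$ lies over $(\alpha,\beta)$}.
\end{equation}
These properties characterize $\lk$.

\subsection{Completions}

We treat unipotent and profinite completion together. In either case the completions of $\pi,\vec\pi,F,P$ are written $\Pi,\vec\Pi,\cF,\cP$, and $\cN$ is the kernel of $\cP\to\Pi\times\Pi$. In the unipotent case, elements are $K$-points, $A=K\pi^\wedge$ and $|A|=K\lambda(S)^\wedge$. In the profinite case, $A=\Zhat[[\Pi]]$ and $|A|=\Zhat[[\lambda(S)]]$. A {\em regular} map is a morphism of schemes in the first case and a continuous map in the second.

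\begin{proposition}
\label{prop:completion}
\begin{enumerate}
\item The map $\cF\to\cP$ is injective, and $\cN$ is the closed normal subgroup of $\cF$ generated by $\tau$.
\item The map $\lk$ extends to a regular homomorphism $\cN\to A$ that satisfies (\ref{eqn:lk}).
\item The map $j$ identifies $\vec\Pi$ with the centralizer of $\tau$ in $\cP$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conjugation action of $P$ on $\cF$ extends to $\cP$. In the profinite case this is because $F$ is finitely generated. In the unipotent case it is because $P$ acts unipotently on $H_1(F)$: it fixes the class of $\tau$ and acts trivially on the quotient $H_1(\pi)$. As $\cF$ has trivial center, it injects into $\cP$. Completion is right exact, so $\cF$ is the kernel of the second projection, and (1) follows.

Since $\cF$ is the free product of $\Pi$ and the completion of $\langle\tau\rangle$, there is a homomorphism $\cF\to A\rtimes\Pi$ that is the identity on $\Pi$ and takes $\tau$ to $1\in A$. Its restriction $\cN\to A$ satisfies (\ref{eqn:lk}) for $p\in\cF$. It therefore agrees with $\lk$ on $N$. By density, (\ref{eqn:lk}) holds for all $p\in\cP$ and $\nu\in\cN$.

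The map $j$ is injective because $\lk(\tau^c)=c$. If $p$ centralizes $\tau$, then $\alpha\beta^{-1}=1$ by (\ref{eqn:lk}). Multiplying $p$ by an element of $j(\vec\Pi)$, we may assume that $p\in\cF$. The centralizer of the basis element $\tau$ in $\cF$ is the closed subgroup it generates. (For the profinite case, see \cite[Thm.~9.1.12]{rz}.) This proves (3).
\end{proof}

\section{A Commutator Description of the Bracket and Cobracket}
\label{sec:commutators}

For $\alpha,\beta,\gamma\in\pi$, define linear maps on $\Z\pi$ by
$$
B_{\alpha,\beta}(h)=|\alpha h\beta h^{-1}|,\qquad T_\gamma(h)=|h|\otimes|h^{-1}\gamma|,\qquad h\in\pi.
$$

\begin{proposition}
\label{prop:formulas}
If $a,b\in P$ lie over $(\alpha,1)$ and $(1,\beta)$, then
\begin{equation}
\label{eqn:bracket}
\{\alpha,\beta\}=-B_{\alpha,\beta}\big(\lk[a,b]\big).
\end{equation}
If $\vec\gamma\in\vec\pi$ lies over $\gamma$ and $a\in P$ lies over $(\gamma,1)$, then
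\begin{equation}
\label{eqn:cobracket}
\vec\delta(\vec\gamma)=T_\gamma\big(\lk[a,j(\vec\gamma)]\big).
\end{equation}
\end{proposition}

\begin{proof}
We first check that the right sides do not depend on the lifts. Let $\nu\in N$ and $l=\lk\nu$. We have $[\nu a,b]=\nu\,[a,b]\,b\nu^{-1}b^{-1}$. So replacing $a$ by $\nu a$ changes $\lk[a,b]$ by $l-l\beta^{-1}$. Likewise, replacing $b$ by $\nu b$ changes it by $\alpha l-l$. Both are killed by $B_{\alpha,\beta}$. In (\ref{eqn:cobracket}) the change is $l-\gamma l\gamma^{-1}$, which is killed by $T_\gamma$.

Represent $\alpha$ and $\beta$ by transverse loops, the first based at $x'$ and missing $x$, the second based at $x$ and missing $x'$. The boundary of the square $(s,u)\mapsto(\alpha(s),\beta(u))$ is a commutator $[a,b]$ of the required kind. The square meets $\Delta$ once for each intersection point $p=\alpha(s)=\beta(u)$. The sign is that of $\det(\dot\alpha,-\dot\beta)$, which is $-\e_p$. The lifted square meets $\Delta_h$ there, where $h=\alpha_{[0,s]}\beta_{[0,u]}^{-1}$. Since $B_{\alpha,\beta}(h)=|\alpha_p\beta_p|$, we obtain (\ref{eqn:bracket}).

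Represent $\vec\gamma$ by the velocity of a generic immersion $\gamma:\R/\Z\to S$ for which $x=\gamma(0)$ is not a double point. We may take $x'=\gamma(\e)$ with $\e>0$ small. Consider the square
$$
[\e,1+\e]\times[0,1]\to S^2,\qquad (s,u)\mapsto\big(\gamma(s+u),\gamma(u)\big).
$$
For $|s-1|<\e$, push the first coordinate slightly to the left of $\gamma$, by a distance that depends only on $s$ and is positive at $s=1$. This strip then misses $\Delta$. The edges $u=0$ and $u=1$ trace the same braid $a$, which lies over $(\gamma,1)$. The other two edges trace $j(\vec\gamma)$. So the boundary of the square is $[a,j(\vec\gamma)]$.

The square meets $\Delta$ at the pairs $(s,u)$ with $s<1$ and $\gamma(s+u)=\gamma(u)$. Set $\gamma'=\gamma_{[u,u+s]}$ and $\gamma''=\gamma_{[u+s,u+1]}$. The sign of the intersection is that of
$$
\det\big(\dot\gamma(s+u),\dot\gamma(s+u)-\dot\gamma(u)\big)=\det\big(\dot\gamma(u),\dot\gamma(s+u)\big).
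$$
This is the intersection number of the initial velocities of $\gamma'$ and $\gamma''$. With $c=\gamma_{[0,u]}$, the lifted square meets $\Delta_h$, where $h=c\gamma'c^{-1}$. Since $h^{-1}\gamma=c\gamma''c^{-1}$, we have $T_\gamma(h)=|\gamma'|\otimes|\gamma''|$. Each double point $p$ gives two such pairs, with $\gamma'$ and $\gamma''$ interchanged. Together they contribute $\e_p|\gamma_p'|\wedge|\gamma_p''|$.
\end{proof}

Replacing $\vec\gamma$ by $\tau\vec\gamma$ adds $T_\gamma(\gamma-1)=|\gamma|\wedge|1|$ to (\ref{eqn:cobracket}). This confirms that (\ref{eqn:delta}) does not depend on $\vec\gamma$.

\begin{corollary}
\label{cor:extend}
The maps $\gold$, $\vec\delta$ and $\delta_f$ extend continuously to both completions. Formulas (\ref{eqn:delta}), (\ref{eqn:bracket}) and (\ref{eqn:cobracket}) hold for all elements of $\Pi$, $\vec\Pi$ and $\cP$.
\end{corollary}

\begin{proof}
The maps $B$ and $T$ are built from the product, coproduct and antipode. So they are defined on $A$ and depend regularly on $\alpha,\beta,\gamma\in\Pi$. As above, the right sides of (\ref{eqn:bracket}) and (\ref{eqn:cobracket}) do not depend on the lifts $a,b\in\cP$. The map $\cP\to\Pi\times\Pi$ has a regular section, not necessarily a homomorphism. So these right sides are regular maps $\Pi\times\Pi\to|A|$ and $\vec\Pi\to|A|\ctens|A|$. By density they are invariant under conjugation in each variable, and (\ref{eqn:delta}) descends to $\Pi$. Finally, regular class functions on $\Pi$ correspond to continuous linear maps on $|A|$, and similarly for $\Pi\times\Pi$ and $\vec\Pi$.
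\end{proof}

\begin{definition}
An automorphism $\Phi$ of $\cP$ is {\em normalized} if it covers an automorphism of $\Pi\times\Pi$ of the form $\phi\times\phi$, and $\Phi(\tau)=\tau^c$ for a unit $c$ of $K$ (resp.\ $\Zhat$).
\end{definition}

A normalized $\Phi$ preserves the centralizer of $\tau$. It thus induces an automorphism $\vec\phi$ of $\vec\Pi$ that covers $\phi$.

\begin{proposition}
\label{prop:equivariance}
If $\Phi$ is normalized, then
$$
\{\phi\alpha,\phi\beta\}=c\,\phi\{\alpha,\beta\},\qquad
\vec\delta\circ\vec\phi=c\,\phi^{\otimes2}\circ\vec\delta,\qquad
\delta_{f\circ\vec\phi^{-1}}\circ\phi=\phi^{\otimes2}\circ\delta_f.
$$
\end{proposition}

\begin{proof}
By (\ref{eqn:lk}), the homomorphisms $\lk\circ\,\Phi$ and $c\,\phi\circ\lk$ agree on the conjugates of $\tau$, and hence on $\cN$. Compute $\{\phi\alpha,\phi\beta\}$ from (\ref{eqn:bracket}) using the lifts $\Phi(a)$ and $\Phi(b)$. As $B_{\phi\alpha,\phi\beta}\circ\phi=\phi\circ B_{\alpha,\beta}$, the first identity results. The second follows in the same way from (\ref{eqn:cobracket}) and $\Phi\circ j=j\circ\vec\phi$. The third follows from the second and (\ref{eqn:delta}), since $f(\vec\phi^{-1}\tau)=c^{-1}f(\tau)$.
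\end{proof}

The following observation holds on every surface of finite type.

\begin{lemma}
\label{lem:faithful}
If $f\in H^1(\Shat;K)$ satisfies $f(\tau)=0$ and $\delta_f$ vanishes on $K\lambda(S)^\wedge$, then $f=0$.
\end{lemma}

\begin{proof}
The class $f$ comes from $H^1(S;K)$. The image of $\delta_f(\gamma)$ in the tensor square of $K\lambda(S)/I^2=K\oplus H_1(S;K)$ is $-f(\gamma)\,[\gamma]\wedge1$. This is non-zero whenever $f(\gamma)\neq0$.
\end{proof}

\section{Rigidity of the Diagonal}
\label{sec:rigidity}

In this section completions are unipotent. Write $\p,\vec\p,\f,\fP,\n$ for the Lie algebras of $\Pi,\vec\Pi,\cF,\cP,\cN$, and set $t=\log\tau$. Then $\p$ is free on generators $e_1,\dots,e_r$, and $\f$ is free on $e_1,\dots,e_r,t$. By Lazard elimination \cite[Ch.~II, \S2.9]{bourbaki}, $\n$ is the completed free Lie algebra on the elements $\ad e_{i_1}\cdots\ad e_{i_s}(t)$, $s\ge0$. Its closed lower central series $\n=\n^1\supset\n^2\supset\cdots$ therefore has quotients
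$$
\n^m/\n^{m+1}=\L_m(A)\subseteq A^{\ctens m},
$$
where $\L_m$ is the completed $m$th Lie power. The class of $t$ in $\L_1(A)=A$ is $1$. By (\ref{eqn:lk}), $\fP$ acts on these quotients through $\p\oplus\p$. In the notation of Lemma~\ref{lem:free}, the action is $(y_1,y_2)\cdot u=y_1u-uy_2$.

\begin{lemma}
\label{lem:coker}
For $m\ge2$, the diagonal copy of $\p$ annihilates no non-zero element of $\L_m(A)/[t,\L_{m-1}(A)]$.
\end{lemma}

\begin{proof}
The decomposition $A=K\oplus I$ is invariant under the diagonal. For finite dimensional $V$, bracketing with $1\in K$ is a natural transformation $\L_{m-1}(K\oplus V)\to\L_m(K\oplus V)$ of polynomial functors of $V$. Polynomial functors are semisimple in characteristic zero, so the cokernel is naturally a summand of the target. Take $V=I/I^s$ and pass to the limit. This embeds the module in question equivariantly in $\L_m(A)$. By Lemma~\ref{lem:free}(1), the invariants of $A^{\ctens m}$ are the multiples of $1^{\otimes m}$, and this is not a Lie element.
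\end{proof}

\begin{theorem}
\label{thm:rigidity}
Let $\Phi$ be an automorphism of $\cP$ that covers an automorphism $\phi\times\phi$ of $\Pi\times\Pi$. Then $\Ad\nu\circ\Phi$ is normalized for some $\nu\in\cN$.
\end{theorem}

\begin{proof}
The centralizer of $\Phi(t)$ is $\Phi(j\vec\p)$, which maps onto the diagonal of $\p\oplus\p$. So the class of $\Phi(t)$ in $\n/\n^2=A$ is central. It is non-zero, and hence is a scalar $c\in K^\times$. We show that $t'=c^{-1}\Phi(t)$ is conjugate to $t$ under $\cN$. Conjugating $t'$ by $\cN$ does not change the image of its centralizer in $\p\oplus\p$.

Suppose that $t'=t+w$, where $w\in\n^m$ and $m\ge2$. For each $y\in j\vec\p$ there is $v\in\n$ with $[y+v,t']=0$. That is,
\begin{equation}
\label{eqn:commute}
[y,w]+[v,t]+[v,w]=0.
\end{equation}
Subtracting a multiple of $t'$ from $v$, we may assume that the class of $v$ in $A$ lies in $I$. Bracketing with $t$ is injective on $I$ and on $\L_i(A)$ for $i\ge2$. Since $[v,t]\in\n^m$ by (\ref{eqn:commute}), it follows that $v\in\n^{m-1}$.

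Now read (\ref{eqn:commute}) modulo $\n^{m+1}$. It says that $y$ annihilates the class of $w$ in $\L_m(A)/[t,\L_{m-1}(A)]$. By Lemma~\ref{lem:coker}, $w\equiv[t,u]\bmod\n^{m+1}$ for some $u\in\n^{m-1}$. As $2m-1\ge m+1$, we obtain
$$
e^{\ad u}(t')\equiv t+w+[u,t]\equiv t\pmod{\n^{m+1}}.
$$
Repeat this for $m=2,3,\dots$. The product of the successive elements $e^u$ converges to the required $\nu$.
\end{proof}

The next result is needed only in Section~\ref{sec:oda}. It is a prounipotent relative of the injectivity theorems of \cite{ihara-kaneko,ntu}, which underlie the proof of Oda's conjecture.

\begin{proposition}
\label{prop:inner}
If an automorphism $\Phi$ of $\cP$ fixes $t$ and covers an inner automorphism of $\Pi\times\Pi$, then $\Phi=\Ad w$ for some $w\in j(\vec\Pi)$.
\end{proposition}

\begin{proof}
The inner automorphism $\Ad(u_1,u_2)$ preserves the image of the centralizer of $t$, which is the diagonal. As $\Pi$ has trivial center, $u_1=u_2$. Adjusting $\Phi$ by $j(\vec\Pi)$, we may assume that it is normalized with $\phi=\id$ and $c=1$. Then $\vec\phi(y)=y+h(y)t$ for some $h\in H^1(S;K)$. Proposition~\ref{prop:equivariance} gives $\delta_{f-h}=\delta_f$ whenever $f(\tau)=1$. So $h=0$ by Lemma~\ref{lem:faithful}, and $\Phi$ fixes $j\vec\p$ pointwise.

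Suppose that $\Phi\equiv\id\bmod\n^m$, as is the case for $m=1$. Then $\Phi-\id$ induces a $1$-cocycle $\kappa:\fP\to\L_m(A)$. Its restriction to $\n$ is $\fP$-equivariant and kills $t$, so it is zero. Thus $\kappa$ is a cocycle on $\p\oplus\p$, and it vanishes on the diagonal. Set $c_i=\kappa(e_i,0)=-\kappa(0,e_i)$. The cocycle condition for the commuting elements $(e_i,0)$ and $(0,e_j)$ is $e_ic_j=c_ie_j$. By Lemma~\ref{lem:free}(2), $c_i=be_i$ with $b\in K$.

If $m=1$, composing $\Phi$ with $\Ad e^{bt}$ makes $\kappa$ vanish. If $m\ge2$, then $be_i$ is both a symmetric tensor and a Lie element, so $b=0$. In both cases $\Phi\equiv\id\bmod\n^{m+1}$. By induction $\Phi=\id$.
\end{proof}

\section{Proof of Theorems~\ref{thm:motivic} and \ref{thm:galois}}
\label{sec:motivic}

Deleting closed points from $X$ gives an open $X'$ whose fundamental group is free of rank at least $2$. The maps $\pi_1(X')\to\pi_1(X)$ and $\pi_1(\Xhat')\to\pi_1(\Xhat)$ are surjective. They induce equivariant quotient maps on the completed modules of loops. The three operations are compatible with them, when classes $f$ are restricted to $\Xhat'$. So continuity and equivariance for $X'$ imply the same for $X$. We may therefore assume that Sections~\ref{sec:braids}--\ref{sec:rigidity} apply to $S=X(\C)$. Continuity is then Corollary~\ref{cor:extend}.

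Let $\sigma$ be an element of $G(K)$ in the unipotent case, and of $\Gal(\bar k/k)$ in the profinite case.

\begin{lemma}
The outer action of $\sigma$ on $\cP$ has a normalized representative $\Phi$. The corresponding $\phi$ represents the outer action of $\sigma$ on $\Pi$.
\end{lemma}

\begin{proof}
The two projections $C\to X$ are morphisms. By (M), any representative $\Phi$ covers $\phi_1\times\phi_2$, where both $\phi_i$ represent $\sigma$.

In the unipotent case, use the surjectivity of $\cP\to\Pi\times\Pi$ to arrange that $\phi_1=\phi_2$, and apply Theorem~\ref{thm:rigidity}.

In the profinite case, $\tau$ generates an inertia group of the geometrically irreducible divisor $\Delta$ of $X^2$. So $\Phi(\tau)$ is conjugate to $\tau^{\chi(\sigma)}$, and we may assume that the two are equal. Then $\Phi$ preserves the centralizer of $\tau$. Hence $\phi_1\times\phi_2$ preserves the diagonal, and $\phi_1=\phi_2$.
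\end{proof}

The map $\Shat\to C$ is not algebraic, so the next statement requires proof.

\begin{lemma}
The automorphism $\vec\phi$ represents the outer action of $\sigma$ on $\vec\Pi$, and $c=\chi(\sigma)$.
\end{lemma}

\begin{proof}
Let $L$ be the complement of the zero section in the line bundle $\cO(\Delta)$ over $X^2$. The canonical section of $\cO(\Delta)$ is a morphism $s:C\to L$. Its derivative along $\Delta$ identifies $TX$ with $\cO(\Delta)|_\Delta$ and so gives a morphism $i:\Xhat\to L$. For $v\in T_yX-\{0\}$, the vector $\e^{-1}s(\exp\e v,y)$ tends to $i(v)$ as $\e\to0^+$. Hence $s_*\circ j=i_*$.

The group $\pi_1(L)$ is a central extension of $\pi\times\pi$ by the infinite cyclic group generated by $s_*\tau$. Since $\tau$ generates $N/[P,N]$, the map $s_*$ identifies $\pi_1(L)$ with $P/[P,N]$. The completion of this group is $\cP/[\cP,\cN]$. The composite of $\lk$ with the augmentation kills $[\cP,\cN]$ and takes $\tau$ to $1$. So $i_*$ maps $\vec\Pi$ isomorphically onto the preimage of the diagonal of $\Pi\times\Pi$. This subgroup is its own normalizer, because $\Pi$ has trivial center.

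By (M) applied to $s$, the automorphism $\Psi$ of $\cP/[\cP,\cN]$ induced by $\Phi$ represents $\sigma$. It satisfies $\Psi\circ i_*=i_*\circ\vec\phi$. Let $\psi$ represent $\sigma$ on $\vec\Pi$. By (M) applied to $i$, there is $w$ with $\Psi\circ i_*=\Ad w\circ i_*\circ\psi$. Then $w$ normalizes the image of $i_*$, and so belongs to it. Thus $\vec\phi$ and $\psi$ differ by an inner automorphism.

The action $\Gm\times\Xhat\to\Xhat$ shows that $\sigma$ multiplies the class of $\tau$ in $H_1(\Xhat)$ by $\chi(\sigma)$. That class is part of a basis, so $c=\chi(\sigma)$.
\end{proof}

By these lemmas, the three identities of Proposition~\ref{prop:equivariance} state that the three maps of Theorem~\ref{thm:motivic}, or their profinite analogues, commute with $\sigma$. This proves both theorems. \qed

\section{Framings and Splittings}
\label{sec:framings}

We use the description of invariant classes in $H^1$ given in \cite[\S5]{jannsen}. Let $Y$ be a smooth, geometrically connected variety. Over $\C$, the Hodge classes of type $(0,0)$ in $H^1(Y;\Q(1))$ are spanned by the classes of units of $Y$. Over a finitely generated field, the Galois invariants of $H^1(Y;\Q_\ell(1))$ are spanned by the classes of units.

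\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Suppose that $f=f_\eta$. A scalar multiple of $u_\eta$ is defined over a finite extension of $k$. It induces a morphism of motives $\Q(-1)=H^1(\Gm)\to H^1(\Xhat)$ with image $\Q f$. So (4) implies (3) by Theorem~\ref{thm:motivic}. Taking realizations, (3) implies (1) and (2).

Assume (1) or (2). Let $\sigma$ be a point of $\pi_1(\MHS)$ or an element of the open subgroup, respectively. By assumption, $\sigma\delta_f\sigma^{-1}=\chi(\sigma)^{-1}\delta_f$. By Theorem~\ref{thm:motivic}, $\sigma\delta_f\sigma^{-1}=\delta_{\sigma f}$. So $h=\chi(\sigma)\sigma f-f$ satisfies $\delta_h=0$. Also $h(\tau)=0$, so $h=0$ by Lemma~\ref{lem:faithful}. Thus $f$ is invariant in $H^1(\Xhat)(1)$. As it is rational, a positive multiple $mf$ is the class of a unit $u$ on $\Xhat_\C$. On each fiber of $\Xhat\to X$, the unit $u$ is a monomial of degree $mf(\tau)=m$. So $u=u_\eta$ for some $\eta$, which is (4).

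Finally, suppose that $f_\eta$ is integral. Then the \'etale cover of $\Xhat_\C$ obtained by adjoining an $m$th root of $u_\eta$ is trivial. An $m$th root of $u_\eta$ is therefore a unit of degree $1$ on the fibers. It defines an algebraic framing with class $f_\eta$.
\end{proof}

\begin{remark}
\label{rem:quasi}
In \cite[\S7]{hain:turaev}, a section $\eta$ is converted to a vector field $\xi$ by topologically trivializing a torsion line bundle on $\Xbar$. The homotopy class of $\xi$ depends on the trivialization. By Theorem~\ref{thm:converse}, the cobracket in \cite[Thm.~7.2]{hain:turaev} should be read as that of the rational framing $f_\eta$. For example, let $\xi$ be a vector field with $\dd=(1,1-2g)$, where $g\ge1$. An algebraic framing with these local degrees would be dual to a $1$-form whose only pole is simple. So $\delta_\xi$ is not a morphism of MHS for any complex structure. Corollary~\ref{cor:formality} still applies to $\xi$.
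\end{remark}

By a {\em Hodge splitting} we mean the grading given by a lift to $\pi_1(\MHS)$ of the weight cocharacter. It splits the weight filtrations of all MHS, compatibly with morphisms and tensor products \cite[\S10.2]{hain:goldman}.

\begin{proof}[Proof of Corollary~\ref{cor:formality}]
The weights of $H^1(\Xhat)$ are $1$ and $2$, and $W_1H^1(\Xhat)=H^1(\Xbar)$. Decompose $f=f_1+f_2$ using the splitting. Then $f_2$ is a rational framing. By Theorem~\ref{thm:motivic}, the bracket and $\delta_{f_2}$ are homogeneous of degree $2$, while $\delta_{f_1}$ has degree $1$. The logarithm of the boundary loop spans a copy of $\Q(1)$. So the splitting is a formality isomorphism for $f_2$, and $\delta_f$ and $\delta_{f_2}$ have the same associated graded.

If $g=0$, or if $g=1$ and $f$ is translation invariant, then $f_1=0$. Otherwise some $d_j$ is non-zero, as $\sum d_j=2-2g$. Pushing $x_j$ around a simple closed curve $\alpha$ is represented in $\Gamma$ by a product $\psi_\alpha$ of opposite Dehn twists. The two curves bound an annulus containing $x_j$, so their rotation numbers differ by $\pm d_j$. Hence $\psi_\alpha$ fixes $H^1(\Xbar)$ and translates $f$ by $\pm d_j$ times the Poincar\'e dual of $\alpha$; cf.\ \cite[\S11]{hain:turaev}.

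Each $\psi_\alpha$ acts trivially on $\Gr^W_\bullet$, so it has rational powers in $\Ubar(\Q)$. A suitable product of such powers carries $\delta_f$ to $\delta_{f-f_1}$. It preserves the bracket and the boundary loop. Composing it with the splitting gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:mtm}}
\label{sec:mtm}

We use the following known results. All variations of MHS are admissible.

\begin{itemize}
\item[(H1)] The truncated path modules $\Q\pi(Y;a,b)/I^s$ of a smooth variety form a variation of MHS as the end points vary. This remains true when $Y$ moves in a smooth family of punctured curves, and with tangential end points \cite{hain:dht,hain-zucker}.

\item[(H2)] If $\V$ is a variation over $Y$ with unipotent global monodromy, then parallel transport $V_a\otimes\Q\pi(Y;a,b)^\wedge\to V_b$ is a morphism of MHS \cite{hain-zucker}. Passing to limits, this also holds for tangential base points on a curve.

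\item[(H3)] Let $\V$ be a variation on the complement of a normal crossing divisor $E$ in a smooth surface, with unipotent local monodromy. Its limit MHS form a variation on the punctured normal bundle of the smooth locus of $E$. At a crossing $uv=0$, the two iterated limits in the directions $\partial/\partial u$ and $\partial/\partial v$ are the same MHS on the nearby stalk. Both have the Hodge filtration of the canonical extension at the origin and the relative weight filtration of $N_u+N_v$ \cite{kashiwara,saito}.

\item[(H4)] The Hodge realization of $\MTM$ is fully faithful, and its image is closed under subquotients. The image contains $\Q\pi(U;a,b)/I^s$ for all standard tangent vectors $a,b$ \cite[Prop.~2.14, \S\S4--5]{deligne-goncharov}.
\end{itemize}
In particular, $\pi_1(\MHS)\to\pi_1(\MTM)$ is surjective.

Choose a stable family $\X\to T$ over a smooth algebraic curve with local parameter $q$, whose only singular fiber is $X_0$ and whose classifying map takes $\partial/\partial q$ to $\qq$. The surface $\X$ is smooth. At each node it has analytic coordinates with $uv=q$, where $\partial/\partial u$ and $\partial/\partial v$ are standard. The signs in $\qq$ do not matter, as the negative of a standard vector is standard. Shrinking $T$, extend $\vv$ to non-zero tangent vectors $\vv_q$ along the section $x_0$.

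Fix $s\ge1$. On the complement in $\X$ of $X_0$ and the marked sections, let $\V$ be the variation with fiber $\Q\pi(X_q;\vv_q,y)/I^s$ over $y\in X_q$. Its local monodromies are unipotent, since Dehn twists act unipotently on $H_1(X_q)$. Let $U_i\cong U$ be the components of $X_0$ with the nodes and marked points removed. The condition $dq=1$ defines a section of the punctured normal bundle of $U_i$. By (H3), we obtain a variation $\V_i$ on $U_i$. Its local system is the restriction of $\V$ to a pair of pants in a nearby fiber, so it is unipotent.

Apply (H3) at the two kinds of crossing. Where the section $x_0$ meets $X_0$, it shows that the limit at $\vv$ of the relevant $\V_i$ is the limit MHS
$$
V=\Q\pi_1(X_\qq,\vv)/I^s.
$$
At a node with branches in $U_i$ and $U_{i'}$, it identifies the limit of $\V_i$ at $\partial/\partial u$ with the limit of $\V_{i'}$ at $\partial/\partial v$. Indeed, on the first branch the limits are taken in the coordinates $(u,q)$, and
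$$
\log u\,(N_u-N_v)+\log q\,N_v=\log u\,N_u+\log v\,N_v.
$$
The right side is symmetric in $u$ and $v$. Topologically, $X_\qq$ is obtained by gluing the real blow-ups of the components along their boundary circles by $\arg u+\arg v=0$. The identification just made is the identity of the stalk at the point $\arg u=\arg v=0$.

By van Kampen's theorem, each loop in $X_\qq$ based at $\vv$ is homotopic to a product $\gamma_1\cdots\gamma_m$ of the following kind. Each $\gamma_l$ is a path in one component between standard vectors $a_l$ and $b_l$. We have $a_1=b_m=\vv$, and $b_l$, $a_{l+1}$ are the two vectors at a node. Fix such a sequence of end points. Transporting the Hodge class $1\in V$ along the paths in turn defines a map
$$
\bigotimes_{l=1}^m\Q\pi(U;a_l,b_l)/I^s\to V,\qquad \gamma_1\otimes\dots\otimes\gamma_m\mapsto\gamma_1\cdots\gamma_m.
$$
It is a morphism of MHS by (H2) and the identifications at the nodes. The images of finitely many of these maps span $V$. By (H4), $V$ and its quotient $\Q\lambda(X_\qq)/I^s$ come from $\MTM$, as do the transition maps between different $s$. \qed

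\section{Proof of Theorem~\ref{thm:oda}}
\label{sec:oda}

Write $\rho$ and $\rho'$ for the surjections of $\pi_1(\MHS)$ onto $\Ghat/\Gbar$ and $\pi_1(\MTM)$.

\begin{proposition}
We have $\ker\rho'\subseteq\ker\rho$.
\end{proposition}

\begin{proof}
We follow the outline in \cite[\S13]{hain:turaev}. It suffices to show that each finite dimensional representation $W$ of $\Ghat/\Gbar$, viewed as a MHS, comes from $\MTM$. Write $W=W'/W''$, where $W'$ and $W''$ are $\Ghat$-invariant subspaces of a sum $E$ of tensor products of some $\Q\pi_1(X,\vv)/I^s$ and its dual. The space $E$ is a fiber of a variation over the moduli space $\M_{g,n+\vec1}$, whose fundamental group is $\Gamma$.

The subspaces $W'$ and $W''$ are fibers of subvariations. To see this, note that $\Gamma$ preserves a lattice in $E$, so it acts trivially on the line $(\det W')^{\otimes2}$. That line is a Hodge substructure at one point, and hence at every point by the theorem of the fixed part \cite{steenbrink-zucker}. So $W'$ is a sub-MHS at every point. The same applies to $W''$.

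Thus $W$ is a fiber of a variation with trivial monodromy. This variation is constant, so $W$ is isomorphic to its limit at $\qq$. That limit is a subquotient of the limit of $E$, which comes from $\MTM$ by Theorem~\ref{thm:mtm}.
\end{proof}

For the opposite inclusion we return to braids, with $S=X$ and unipotent completions. Take the base points $x,x'$ in a small punctured disk about $x_0$. The space of pairs of distinct points in this disk is homotopy equivalent to
$$
C_0=(\C^*)^2-\Delta\cong U\times\C^*,\qquad (u_1,u_2)\mapsto(u_1/u_2,u_2).
$$
The inclusion of the disk induces a homomorphism
$$
\iota:\fP_0:=\operatorname{Lie}\pi_1^\un(C_0)=\p(U)\oplus\Q\zeta\to\fP.
$$
Here $\p(U)$ is the Lie algebra of $\pi_1^\un(U,\ww)$, where $\ww$ is a standard vector at $1$. It is free on the logarithms $t_0,t_1$ of loops about $0$ and $1$, and $\iota(t_1)=t$. Let $z\in\p$ be the logarithm of the loop about $x_0$. It is non-zero. The element $\iota(\zeta)$ lies over $(z,z)$, and $\iota(t_0)$ lies over $(z,0)$. So $\iota(t_0)$ and $t$ are linearly independent elements of $\f$, and $\iota$ is injective on $\p(U)$.

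\begin{lemma}
\label{lem:iota}
The homomorphism $\iota$ commutes with each $\sigma\in\pi_1(\MHS)(K)$ up to an inner automorphism of $\cP$.
\end{lemma}

\begin{proof}
Blow up $(X\cup\{x_0\})^2$ at $(x_0,x_0)$ and delete the strict transforms of the two axes and the diagonal. What remains is the union of $C$ and a smooth divisor whose punctured normal bundle is $C_0$. By (H1) and (H3), the completed module of paths from the base point of $C$ to a point of $C_0$ has a limit MHS. Its coproduct and its left $\Q\pi_1(C)^\wedge$-module structure are morphisms of MHS. By (H2), so is its right $\Q\pi_1(C_0)^\wedge$-module structure. Let $p$ be the path that defines $\iota$, so that $\iota(u)p=pu$. Then $\sigma(p)$ is group-like, so $\sigma(p)=wp$ with $w\in\cP$. Applying $\sigma$ to $\iota(u)p=pu$ gives $\sigma(\iota u)=w\,\iota(\sigma u)\,w^{-1}$.
\end{proof}

\begin{proposition}
We have $\ker\rho\subseteq\ker\rho'$.
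\end{proposition}

\begin{proof}
Let $\sigma$ be a $K$-point of $\ker\rho$. It acts on $\pi_1^\un(X,\vv)$ as an element of $\Gbar$. It therefore fixes $z$, so $\chi(\sigma)=1$. Let $\Phi_0$ be the automorphism of $\fP_0$ that is $\sigma$ on $\p(U)$ and fixes $\zeta$. It represents $\sigma$ and fixes $t_1$. By Lemma~\ref{lem:iota}, there is a representative $\Phi$ of $\sigma$ on $\cP$ with $\Phi\circ\iota=\iota\circ\Phi_0$.

Represent the elements of $\Gamma$ by diffeomorphisms that are the identity on the disk. Then $\Gamma$ acts on $\cP$. It fixes the image of $\iota$ pointwise and covers the diagonal action on $\Pi\times\Pi$. Its Zariski closure in $\Aut\cP$ has the same properties and surjects onto $\Gbar$. After enlarging $K$, we can therefore find $\mu$ in this closure such that $\mu\Phi$ covers an inner automorphism of $\Pi\times\Pi$. Since
$$
\mu\Phi\circ\iota=\iota\circ\Phi_0,
$$
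the automorphism $\mu\Phi$ fixes $t$ and $\iota(\zeta)$.

By Proposition~\ref{prop:inner}, $\mu\Phi=\Ad w$ with $w\in j(\vec\Pi)$. The image of $w$ in $\Pi$ centralizes $z$, and so lies in $\exp(Kz)$. The element $\iota(\zeta)$ commutes with $t$, so it is a lift of $z$ to $j\vec\p$. Hence $w=\exp(a\,\iota(\zeta)+bt)$ for some $a,b\in K$. As $\zeta$ is central in $\fP_0$ and $\iota$ is injective on $\p(U)$, we conclude that $\sigma$ acts on $\p(U)$ as $e^{b\ad t_1}$.

The two-step nilpotent quotient of $\p(U)$ is an extension of $\Q(1)^2$ by $\Q(2)$ in $\MTM$. It splits, because $\operatorname{Ext}^1_\MTM(\Q,\Q(1))=\Z^\times\otimes\Q=0$. So $\sigma$ acts trivially on it, which forces $b=0$. Thus $\sigma$ acts trivially on $\p(U)$. By Brown's theorem \cite{brown}, $\pi_1(\MTM)$ acts faithfully on $\p(U)$. Hence $\rho'(\sigma)=1$.
\end{proof}

This completes the proof of Theorem~\ref{thm:oda}.

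\begin{proof}[Proof of Corollary~\ref{cor:krv}]
The prounipotent radical $\U^\MT$ of $\MT_{X,\vv}$ acts trivially on $H_1(\Xbar)$, and it fixes $\delta_f$ by Theorem~\ref{thm:converse}. The same is then true of $\Uhat^\dd$, so $\Uhat^\dd\cap\Gbar=\Ubar^\dd$. Consequently $\Uhat^\dd/\Ubar^\dd$ is the image of $\U^\MT$ in $\Ghat/\Gbar\cong\pi_1(\MTM)$. The group $\MT_{X,\vv}$ surjects onto $\Ghat/\Gbar$, so this image is the prounipotent radical $\K$. The sequence splits because $\K$ is a free prounipotent group.
\end{proof}

\end{document}
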